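\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathcal Q}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spt}{\operatorname{spt}}

\begin{document}
\title{Minimal surfaces spanning two convex curves:\\ genus one and the stable case}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Meeks conjectured that a compact connected minimal surface bounded by two convex curves in parallel planes is an annulus. For smooth curves we prove that such a surface never has genus one, and that it is an annulus whenever it is stable. No symmetry and no closeness of the planes is assumed. The first result also holds for extremal pairs of curves in non-parallel planes. The second holds in every dimension, and for partially free surfaces with an arbitrary constant contact angle. As corollaries, the stable solution is unique and the area minimizers are smooth in all dimensions. Unstable surfaces of genus at least two are not covered.
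\end{abstract}

\section{Introduction}
Let $R$ be a compact connected surface with boundary, orientable or not, which carries a conformal structure. By a \emph{minimal surface} we understand a non-constant continuous map $X:R\to\R^3$ which is smooth in the interior and satisfies
\begin{equation}\label{1.1}
\Delta X=0,\qquad |X_u|=|X_v|,\qquad X_u\cdot X_v=0
\end{equation}
in local conformal parameters $u,v$. Branch points and self-intersections are permitted. We study such surfaces for the following boundary data.

\begin{definition}{\bf(Convex configuration)}\label{d1}\\
For $j=0,1$ let $P_j\subset\R^3$ be a plane, and let $K_j\subset P_j$ be a compact convex region bounded by a regular $C^\infty$-curve $\Gamma_j$. If $K_0\cap P_1=\emptyset$ and $K_1\cap P_0=\emptyset$, we call $\{\Gamma_0,\Gamma_1\}$ a \emph{convex configuration}. It is \emph{parallel} if the two planes are parallel. A minimal surface \emph{spans} the configuration if it maps $\partial R$ homeomorphically onto $\Gamma_0\cup\Gamma_1$.
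\end{definition}

The theorem of Rad\'o and Kneser says that a minimal disc is a graph if its contour projects simply onto a convex curve. Sauvigny \cite{Sa}, Hildebrandt--Sauvigny \cite{HS} and M\"uller \cite{Mu} have carried this principle over to stable surfaces of prescribed mean curvature and to partially free boundaries. Its counterpart for two contours is due to Shiffman \cite{Sh}: a minimal annulus spanning a parallel configuration meets all intermediate planes in convex curves. Meeks and White \cite{MW1,MW2} showed that a convex configuration bounds at most two minimal annuli.

In all these statements the topological type is prescribed. Such a hypothesis can be essential. A disc of constant mean curvature spanning a circle is umbilical \cite{Es,MN}, whereas there are other solutions of higher genus \cite{Ka}. For two convex curves it is expected to be superfluous.

\medskip\noindent
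{\bf Convex curve conjecture} (Meeks, see \cite{MW1,MP}). {\it Every minimal surface spanning a parallel configuration is an annulus.}
\medskip

The same is expected for all convex configurations, see \cite{MW2,MP}. The conjecture was confirmed by Schoen \cite{Sc} for curves with two common planes of symmetry orthogonal to $P_0$, by Ros \cite{Ro} when $\Gamma_1$ is an orthogonal translate of $\Gamma_0$, and by Traizet \cite{Tr} for planes close to each other. Ekholm, White and Wienholtz \cite{EWW} proved that a counterexample would be embedded, with genus bounded in terms of the curves. To our knowledge, neither a single positive genus nor the stable case has been settled for general curves. Even two circles with different axes are recorded as open in \cite{Tr}.

We exclude genus one for all convex configurations, and we prove the conjecture for stable surfaces of arbitrary topological type. We do not prove the full conjecture.

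The proofs are independent of each other. For genus one, we complete the Gauss map to a double covering of the sphere and count the nodal domains of the difference of the two support functions. The spectrum of the sphere enters as in the study of annuli in \cite{MW1}. For stable surfaces we follow the scheme of \cite{Sa,Mu}: a function which measures the failure of the desired property is inserted into the second variation. Our function is a two-point function in the spirit of Andrews \cite{An}, and stability was combined with such a function by De Philippis and Goldman \cite{DG}. Here the two points are required to have the same height, as in the work of Korevaar \cite{Ko} and Weinkove \cite{We} on convex level sets.

Section 2 contains the statements and a preparatory lemma. Genus one is treated in Section 3. In Section 4 we derive a differential inequality for the two-point function. Section 5 adds its boundary conditions, proves the theorem on stable surfaces, and ends with the application to Plateau's problem.

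\section{Notations and main results}
For a convex configuration we let $\ell_j$ be the affine function which vanishes on $P_j$, is positive on $K_{1-j}$, and has unit gradient $e_j$. The following facts are known.

\begin{lemma}{\bf(Ekholm, White, Wienholtz)}\label{l1}\\
A minimal surface spanning a convex configuration is a smooth embedding. Its image $\Sigma$ meets $P_j$ only along $\Gamma_j$, and it does so transversally. In particular, $\Sigma\cup K_0\cup K_1$ bounds a domain $W$, and $\Sigma$ is orientable.
\end{lemma}

\begin{proof}
The map $X$ is smooth up to the boundary, see \cite{DHT}. The harmonic function $\ell_j\circ X$ is positive in the interior, and Hopf's lemma gives the transversality and excludes boundary branch points.

Let $p$ be the image of an interior point. The function $\log|X-p|$ is subharmonic, with a point mass $2\pi(1+b)$ at every preimage of $p$ of branching order $b\ge0$. By the divergence theorem, the sum of these masses is at most the length of the radial projection of $\Gamma_0\cup\Gamma_1$ to the unit sphere about $p$. Each $\Gamma_j$ projects to a convex curve in an open hemisphere, which is shorter than $2\pi$. So $p$ has exactly one preimage, and this is no branch point.
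\end{proof}

Our first main result reads as follows.

\begin{theorem}\label{t1}
No minimal surface of genus one spans a convex configuration.
\end{theorem}

The second result is stated in $\R^{m+1}$, $m\ge2$. Let $e$ be the last coordinate vector, and set $z(x):=x\cdot e$, $Z:=\{0<z<1\}$ and $P_j:=\{z=j\}$. Vectors orthogonal to $e$ are \emph{horizontal}, and the intersection of a set with a hyperplane $\{z=\mbox{const}\}$ is a \emph{slice}. Let $K_j\subset P_j$ be compact convex bodies with smooth boundaries $\Gamma_j$.

A compact, connected, smoothly embedded minimal hypersurface $\Sigma$ with boundary on both $P_0$ and $P_1$ meets these hyperplanes transversally. It divides $Z$ into a bounded domain $W$ and an unbounded one. We write $N$ for the unit normal pointing out of $W$, $S:=dN$ for the Weingarten map, and $L:=\Delta+|S|^2$ for the Jacobi operator. We consider two boundary conditions:
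\begin{itemize}
\item[(F)] \emph{Fixed boundary:} $\partial\Sigma=\Gamma_0\cup\Gamma_1$. Here we put $\Lambda:=\emptyset$.
\item[(P)] \emph{Partially free boundary:} $\partial\Sigma=\Lambda\cup\Gamma_1$, where the free trace $\Lambda\subset P_0$ is non-empty and may have several components. On $\Lambda$ we require $N\cdot e=\cos\gamma$ with a given angle $\gamma\in(0,\pi)$.
\end{itemize}
Wherever $\nabla z\ne0$ on $\Sigma$, we set $t:=\nabla z/|\nabla z|$. Along $\Lambda$ this is the inner conormal, and we put $q:=\cot\gamma\;(St\cdot t)$.

\begin{definition}\label{d2}
We call $\Sigma$ \emph{stable} if
\begin{equation}\label{2.1}
\Q(\varphi):=\int_\Sigma\big(|\nabla\varphi|^2-|S|^2\varphi^2\big)-\int_\Lambda q\varphi^2\ \ge\ 0
\end{equation}
for all smooth $\varphi$ which vanish near $\partial\Sigma\setminus\Lambda$.
\end{definition}

In case (F), $\Q$ is the second variation of area. In case (P), it is the second variation of the capillary energy, see \cite{RS}.

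A \emph{comparison set} in case (F) is a compact set $M\subset\overline Z$ with $M\cap P_j\subset K_j$, such that $M\cap Z$ is the support of a stationary $m$-varifold in $Z$. In case (P) it is any hypersurface as above which satisfies (P) with the same $\Gamma_1$ and $\gamma$. No stability is required of $M$.

\begin{theorem}\label{t2}
Let $\Sigma\subset\R^{m+1}$ be a compact, connected, embedded, stable minimal hypersurface which satisfies {\rm(F)} or {\rm(P)}. Then:
\begin{itemize}
\item[(i)] The slices of $W$ are convex, and $\nabla z\ne0$ on $\Sigma$. In particular, $\Sigma$ is diffeomorphic to $S^{m-1}\times[0,1]$. In case {\rm(P)}, the free trace bounds a convex body.
\item[(ii)] Every comparison set satisfies $M\cap Z\subset\overline W$. In particular, $\Sigma$ is the only hypersurface with the stated properties.
\end{itemize}
\end{theorem}

\begin{corollary}\label{c1}
A minimal surface which spans a parallel configuration and is not an annulus is unstable and has genus at least two. If the curves are circles, every spanning minimal surface which is stable or has genus at most one is part of a catenoid or of one of Riemann's examples.
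\end{corollary}

\begin{proof}
The first statement follows from Lemma \ref{l1} and Theorems \ref{t1} and \ref{t2}. The second then follows from Shiffman's theorem \cite{Sh} that a minimal annulus spanning two circles in parallel planes is foliated by circles.
\end{proof}

\section{The support function and proof of Theorem \ref{t1}}
In this section $\Sigma\subset\R^3$ is the image of a minimal surface of genus $g$ which spans a convex configuration, and $N$ points out of $W$. We first dispose of boundary points with vanishing curvature.

\begin{lemma}\label{l2}
There is a convex configuration whose curves have positive curvature and which is spanned by a minimal surface diffeomorphic to $\Sigma$.
\end{lemma}

\begin{proof}
Choose a vector field $V$ along $\Sigma$ with $V\cdot N=1$ which is tangent to $P_j$ along $\Gamma_j$. For small $u\in C^{2,\alpha}(\Sigma)$, the surface $x+uV$ has its boundary in $P_0\cup P_1$. The linearization of its mean curvature at $u=0$ is a multiple of $L$.

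Fix a closed arc $I\subset\Gamma_0$ on which the curvature is positive. The solutions of $L\varphi=0$, $\varphi|_{\partial\Sigma}=0$, form a space of finite dimension. By unique continuation, the conormal derivative of a nontrivial solution does not vanish identically on $I$. So there is a finite-dimensional space $\mathcal V$ of smooth functions supported in $I$ to which none of these derivatives is orthogonal. By the Fredholm alternative and Green's formula, $L$ maps $\{u\in C^{2,\alpha}(\Sigma):u|_{\partial\Sigma}\in\mathcal V\}$ onto $C^\alpha(\Sigma)$.

The implicit function theorem now gives, for each small $u_0\in C^{2,\alpha}(\partial\Sigma)$, a minimal surface $x+uV$ with $u|_{\partial\Sigma}-u_0\in\mathcal V$ and $\|u\|\le C\|u_0\|$. Take for $u_0$ a smooth function which describes approximations of $\Gamma_0,\Gamma_1$ by curves of positive curvature. If $u_0$ is small enough, the correction from $\mathcal V$ keeps the curvature positive on $I$, and it changes nothing elsewhere.
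\end{proof}

From now on both curves have positive curvature. On $S^2\setminus\{\pm e_j\}$ we use the coordinates
$$(n,p)\mapsto\frac{n+pe_j}{\sqrt{1+p^2}},\qquad n\perp e_j,\quad|n|=1,\quad p\in\R .$$
At a point of $\Gamma_j$, the coordinate $n$ of $N$ is the outer normal of $K_j$. Hence $N$ maps $\Gamma_j$ diffeomorphically onto a curve $\{p=p_j(n)\}$. This curve bounds the closed \emph{cap}
$$U_j:=\{p\ge p_j(n)\}\cup\{e_j\}.$$
We write $h_j(\xi):=\max_{y\in K_j}y\cdot\xi$ for the support function of $K_j$. For every $y\in\R^3$ we have
\begin{equation}\label{3.1}
y\cdot(n+pe_j)-h_j(n+pe_j)=y\cdot n-h_j(n)+p\,\ell_j(y).
\end{equation}

Attach a copy of $U_j$ to $\Sigma$ along $\Gamma_j$ by means of $N$, for $j=0,1$. This gives a closed surface $\hat\Sigma$ of genus $g$. We extend $N$ to the attached caps by the identity.

\begin{lemma}\label{l3}
The caps $U_0,U_1\subset S^2$ are disjoint. The map $N:\hat\Sigma\to S^2$ is a branched covering of degree $g+1$, all of whose branch points lie in $\Sigma\setminus\partial\Sigma$.
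\end{lemma}

\begin{proof}
\begin{enumerate}
\item Let $x\in\Gamma_1$ and $\xi:=N(x)$, so that $h_1(\xi)=x\cdot\xi$. If $h_0(\xi)\le h_1(\xi)$, then $\Sigma$ would lie on one side of its tangent plane at $x$, contrary to Hopf's lemma. Thus $h_0>h_1$ on $\partial U_1$. Since $\ell_1>0$ on $K_0$, formula (\ref{3.1}) shows that $h_0>h_1$ on all of $U_1$. In the same way $h_1>h_0$ on $U_0$, and the caps are disjoint.

\item At $x\in\Gamma_j$ let $\tau$ be a unit tangent of $\Gamma_j$. The inner conormal is
$$\nu=\frac{e_j-pn}{\sqrt{1+p^2}},$$
and it points in the direction of increasing $p$ on $S^2$. We have $S\tau\cdot\tau>0$ and $\tr S=0$, so $S$ is invertible and indefinite. Choose $v=\nu+c\tau$ with $Sv\cdot\tau=0$. Then $Sv\cdot\nu=Sv\cdot v<0$, so $Sv$ is a negative multiple of $\nu$. Therefore $N$ maps a collar of $\Gamma_j$ in $\Sigma$ diffeomorphically onto a collar of $\partial U_j$ \emph{outside} $U_j$. The extended map is thus a local homeomorphism along $\Gamma_j$. As the Gauss map is anticonformal and non-constant on $\Sigma$, we obtain a branched covering of some degree $k$.

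\item Let $\theta$ be the polar angle of $n$. The geodesic curvature of $\Gamma_j$ in $\Sigma$ satisfies
$$\int_{\Gamma_j}\kappa_g\,ds=\int_0^{2\pi}\frac{p_j}{\sqrt{1+p_j^2}}\,d\theta=2\pi-|U_j|.$$
The total Gaussian curvature of $\Sigma$ is $-(4\pi k-|U_0|-|U_1|)$. The Gauss--Bonnet theorem gives $4\pi-4\pi k=-4\pi g$, that is, $k=g+1$.\qedhere
\end{enumerate}
\end{proof}

We define the \emph{support function} $H:\hat\Sigma\to\R$ by
$$H(x):=x\cdot N(x)\ \mbox{ on }\Sigma,\qquad H:=h_j\ \mbox{ on the attached cap }U_j.$$
Away from the branch points we regard $H$ locally as a function on $S^2$. Its gradient is the tangential part of $x$ on $\Sigma$, and the tangential part of the support point of $K_j$ on the cap. Hence $H$ is of class $C^1$ across $\Gamma_j$. The minimality of $\Sigma$ and the convexity of $h_j$ give, in the weak sense,
\begin{equation}\label{3.2}
\Delta_{S^2}H+2H\ge0,\quad\mbox{with equality outside the attached caps.}
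\end{equation}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose that $g=1$. Then $N:\hat\Sigma\to S^2$ is a double covering, and it has four branch points by the Riemann--Hurwitz formula. Let $\iota$ be the involution which exchanges the sheets, and put $d:=H-H\circ\iota$. The function $|d|$ descends to a Lipschitz function $\delta\ge0$ on $S^2$. We call the components of $\{\delta>0\}$ \emph{faces}. Over a face, one sheet is the \emph{upper} and the other the \emph{lower} sheet, according to the size of $H$.

\begin{enumerate}
\item \emph{The caps.} Each $\xi\in U_j$ has one preimage in the attached cap. By Lemma \ref{l3}, the other one is a point $Y(\xi)\in\Sigma\setminus\partial\Sigma$, which is no branch point and depends smoothly on $\xi$. By (\ref{3.1}),
$$D_j:=\sqrt{1+p^2}\,\big(H(Y)-h_j\big)=Y\cdot n-h_j(n)+p\,\ell_j(Y),$$
where the first $h_j$ is evaluated at $\xi$. Since $\partial_pY$ is orthogonal to $n+pe_j$, we obtain
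\begin{equation}\label{3.3}
\partial_pD_j=\ell_j(Y)>0\quad\mbox{on }U_j\setminus\{e_j\}.
\end{equation}
At the pole $e_j$ we have $H(Y)-h_j=\ell_j(Y)>0$. Consider the set $B_j$ of those points of $U_j$ over which the attached cap is the strictly lower sheet. It contains $e_j$, and by (\ref{3.3}) it contains with each point the meridian arc from that point to $e_j$. So $B_j$ is connected and lies in a single face.

We call a face \emph{good} if it contains neither $B_0$ nor $B_1$. At least one face and at most two faces are not good.

\item \emph{There is at most one good face.} Over a good face $\Omega$, the lower sheet avoids the attached caps. Hence (\ref{3.2}) gives $\Delta_{S^2}\delta+2\delta\ge0$ in $\Omega$. Testing with $(\delta-\varepsilon)^+$ and letting $\varepsilon\to0$, we find
\begin{equation}\label{3.4}
\int_\Omega\big(|\nabla\delta|^2-2\delta^2\big)\le0.
\end{equation}
Suppose that $\Omega'$ and $\Omega''$ are different good faces. Choose $c>0$ such that $f:=\delta\,1_{\Omega'}-c\,\delta\,1_{\Omega''}$ has mean value zero. By (\ref{3.4}), $\int|\nabla f|^2\le2\int f^2$. The first positive eigenvalue of $S^2$ is $2$, so $f$ is the restriction of a nonzero linear function. But $f$ vanishes on the open face containing $B_0$, which is impossible.

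\item \emph{There are at least four faces.} Let $w$ be a conformal parameter at a branch point with $\iota(w)=-w$. Translations do not change $d$, so we may assume that this point is the origin of $\R^3$. We have $dH=x\cdot dN$. Here $x$ is, to leading order, a linear isomorphism onto the tangent plane, and $N-N(0)$ is a conformal quadratic map into the same plane. Thus $|\nabla H|$ is comparable to $|w|^2$. It follows that $H=P(w)+O(|w|^4)$ and
$$d=2P(w)+O(|w|^4)$$
with a homogeneous cubic polynomial $P\ne0$.

Over $S^2\setminus(U_0\cup U_1)$, the function $d$ solves $\Delta d+|\nabla N|^2d=0$ in conformal parameters. This part of $\hat\Sigma$ is connected, and $d$ does not vanish identically there. By the theorem of Hartman and Wintner \cite{HW}, the critical zeros of $d$ are isolated, and exactly $2r$ nodal arcs issue from a zero of order $r$. So six arcs issue from each branch point, and they project to three arcs on $S^2$.

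By (\ref{3.3}) and the $C^1$-regularity of $H$, the set $\{\delta=0\}$ is a regular $C^1$-curve near each of its points in $U_0\cup U_1$. Altogether, $\{\delta=0\}$ is a finite graph on $S^2$. All its vertices have degree at least two, and the four branch values have degree three. Euler's formula shows that the number of faces is at least
$$2+\frac12\sum_{\rm vertices}(\deg-2)\ \ge\ 4 .$$
\end{enumerate}
Steps 1 and 2 allow at most three faces. This contradiction proves the theorem.
\end{proof}

\begin{remark}
For $g\ge2$ the covering has at least three sheets. The difference of two consecutive values of $H$ then has concave kinks where a third sheet crosses, and (\ref{3.4}) is lost.
\end{remark}

\section{A differential inequality for the two-point function}
We turn to the setting of Theorem \ref{t2}. In this section $\Sigma$ is any bounded, smooth minimal hypersurface without boundary in the open slab $Z$, with unit normal $N$, and $M$ is a comparison set. We use the maximum principle for stationary varifolds in the following form, see White \cite{Wh}. If $G$ is a $C^2$-function near $y_0\in M\cap Z$, if $G|_M$ has a local maximum at $y_0$, and if $\xi:=\nabla G(y_0)\ne0$, then
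\begin{equation}\label{4.1}
\tr_{\xi^\perp}D^2G(y_0)\le0.
\end{equation}
For smooth $M$ this just says $\Delta_MG(y_0)\le0$.

Our test function is
\begin{equation}\label{4.2}
\psi(x):=\max\Big(\{0\}\cup\big\{(y-x)\cdot N(x)\,:\ y\in M,\ z(y)=z(x)\big\}\Big),\quad x\in\Sigma .
\end{equation}
It is bounded, non-negative and upper semicontinuous. At a point where $N$ is not vertical, we let $E$ be the space of horizontal tangent vectors, and $S_E$ the symmetric endomorphism of $E$ induced by $S$.

\begin{proposition}\label{p1}
Let $\varphi$ be of class $C^2$ near $x_0\in\Sigma$, with $\varphi\ge\psi$ and $\varphi(x_0)=\psi(x_0)$. Then $L\varphi(x_0)\ge0$.

If moreover $\psi(x_0)>0$, $L\varphi(x_0)=0$ and $S_E(x_0)\ne0$, then $\varphi$ and $a\cdot N$ agree to first order at $x_0$, for some horizontal vector $a$ with $|a|\le\operatorname{diam}(\Sigma\cup M)$.
\end{proposition}

\begin{proof}
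If $\psi(x_0)=0$, then $\varphi$ has the local minimum $0$ at $x_0$, and $L\varphi(x_0)\ge0$. So let $\psi(x_0)>0$, and let the maximum in (\ref{4.2}) be attained at $y_0$. Then $N(x_0)$ is not vertical.

\begin{enumerate}
\item The function $f(x,y):=(y-x)\cdot N(x)-\varphi(x)$ is non-positive for $y\in M$ with $z(y)=z(x)$, and it vanishes at $(x_0,y_0)$. Hence $\nabla_xf(x_0,y_0)=\mu\nabla z(x_0)$ for some $\mu\in\R$. We put
$$F(x,y):=f(x,y)-\mu z(x),\qquad \xi:=N(x_0)+\mu e .$$
Then $\nabla_xF(x_0,y_0)=0$. Since $z$ is harmonic on $\Sigma$ and $(y_0-x)\cdot N$ is a Jacobi field, we also have
\begin{equation}\label{4.3}
\Delta_xF(x_0,y_0)=-L\varphi(x_0).
\end{equation}

\item The vectors $\xi$ and $N(x_0)$ have the same nonzero horizontal part. So there are orthogonal decompositions $T_{x_0}\Sigma=E\oplus\R t$ and $\xi^\perp=E\oplus\R t'$, where $t'$ is a unit vector with $t'\cdot e>0$. Set $\beta:=(t'\cdot e)/(t\cdot e)>0$. Choose an isometry $O$ of $E$ with $\tr(S_EO)=\tr|S_E|$, where $\tr|S_E|$ is the sum of the moduli of the eigenvalues.

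Using $z$ as one of the local coordinates on $\Sigma$, we find a smooth map $y\mapsto x(y)\in\Sigma$, defined near $y_0$ in $\R^{m+1}$, with
$$x(y_0)=x_0,\qquad z(x(y))=z(y),\qquad B|_E=\beta O,\qquad Bt'=\beta t,$$
where $B$ is its differential at $y_0$. Note that $B$ maps $\xi^\perp$ conformally onto $T_{x_0}\Sigma$.

\item The function $G(y):=f(x(y),y)=F(x(y),y)+\mu z(y)$ has a local maximum on $M$ at $y_0$. As $\nabla_xF(x_0,y_0)=0$, we have $\nabla G(y_0)=\xi$ and
$$D^2G(y_0)(v,v)=\nabla_x^2F(Bv,Bv)+2\,v\cdot SBv .$$
Minimality gives $t'\cdot St=(t'\cdot t)(t\cdot St)=-(t'\cdot t)\tr S_E$. Taking the trace over $\xi^\perp$, we infer from (\ref{4.1}) and (\ref{4.3})
$$0\ \ge\ -\beta^2L\varphi(x_0)+2\beta\big(\tr|S_E|-(t'\cdot t)\tr S_E\big).$$
Consequently,
\begin{equation}\label{4.4}
L\varphi(x_0)\ \ge\ \frac2\beta\,\big(1-|t'\cdot t|\big)\tr|S_E|\ \ge\ 0 .
\end{equation}
If $L\varphi(x_0)=0$ and $S_E\ne0$, then $t'=t$ and thus $\mu=0$. This is the second assertion, with $a=y_0-x_0$.\qedhere
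\end{enumerate}
\end{proof}

\begin{lemma}\label{l4}
We have $\psi\in H^1_{\rm loc}(\Sigma)$ and $L\psi\ge0$ in the weak sense. If $L\psi=0$ weakly, then $\psi$ is smooth.
\end{lemma}

\begin{proof}
Locally, let $f\ge|S|^2\psi$ be smooth and solve $\Delta\chi=f$. By Proposition \ref{p1}, every $C^2$-function touching $\psi+\chi$ from above has non-negative Laplacian at the point of contact. So $\psi+\chi$ is subharmonic. Being bounded, it belongs to $H^1_{\rm loc}$, and $\Delta\psi\ge-f$ weakly. Now let $f$ decrease to the upper semicontinuous function $|S|^2\psi$. The last statement follows from Weyl's lemma, because a subharmonic function is determined by its values almost everywhere.
\end{proof}

\section{Boundary conditions for the two-point function and proof of Theorem \ref{t2}}
Now $\Sigma$ is as in Theorem \ref{t2}. Let $N'$ be the horizontal part of $N$, and put $n:=N'/|N'|$ where $N'\ne0$. We write $\Q(\cdot,\cdot)$ for the bilinear form of (\ref{2.1}), and $\rho$ for the distance to the fixed boundary $\partial\Sigma\setminus\Lambda$.

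\begin{lemma}\label{l5}
There is a constant $C$ with $\psi\le C\rho$. Moreover, $\Q(\psi,\varphi)\le0$ for all bounded $\varphi\in H^1(\Sigma)$ with $\varphi\ge0$ which vanish near the fixed boundary.
\end{lemma}

\begin{proof}
\begin{enumerate}
\item Let $\bar x\in\Gamma_j$ be a point of the fixed boundary nearest to $x$. Every $y\in M$ with $z(y)=z(x)$ lies within distance $C\rho(x)$ of some $\bar y\in K_j$. In case (F) this holds because $M$ lies in the convex hull of $K_0\cup K_1$. In case (P) it holds because $M$ meets $P_1$ transversally. Since $n(\bar x)$ is the outer normal of the convex set $K_j$, we have $(\bar y-\bar x)\cdot N(\bar x)\le0$. As $N$ is Lipschitz, $\psi\le C\rho$ follows. In case (F), Lemma \ref{l4} completes the proof.

\item In case (P), parametrize $M$ near its free trace $\Lambda_M$ by $Y(\lambda,s)$, where $\lambda\in\Lambda_M$ and $z(Y(\lambda,s))=s$. Near $\Lambda$, the function $\psi$ is the maximum of $0$ and of the smooth functions
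$$\psi_\lambda(x):=\big(Y(\lambda,z(x))-x\big)\cdot N(x).$$
In particular it is Lipschitz there.

Let $x\in\Lambda$, and let $\lambda$ maximize $\psi_\lambda(x)$. Then $y:=Y(\lambda,0)$ maximizes $y\cdot n(x)$ on $\Lambda_M$. The contact angles agree, so the outer normal of $M$ at $y$ is $N(x)$. With the horizontal vector $a:=y-x$ we therefore have $\partial_t\psi_\lambda=a\cdot St$ at $x$. Since $N\cdot e$ is constant on $\Lambda$, the vector $t$ is a principal direction. Also $a\cdot t=-\cot\gamma\;(a\cdot N)$. Thus
\begin{equation}\label{5.1}
\partial_t\psi_\lambda+q\psi_\lambda=0\quad\mbox{at }x .
\end{equation}

\item Almost everywhere near $\Lambda$, the value and the gradient of $\psi$ are those of the zero function or of a maximizing $\psi_\lambda$. Extend $q$ continuously. By (\ref{5.1}) and compactness, $\partial_t\psi+q\psi$ tends to zero uniformly, off a null set, as $z\to0$. For smooth $\varphi\ge0$, test $L\psi\ge0$ with $\varphi\min\{z/\varepsilon,1\}$. The derivative of the cut-off contributes
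$$\frac1\varepsilon\int_{\{z<\varepsilon\}}\varphi\,|\nabla z|\,\partial_t\psi\ \longrightarrow\ -\int_\Lambda q\psi\varphi\qquad(\varepsilon\to0).$$
This gives $\Q(\psi,\varphi)\le0$. General $\varphi$ are obtained by approximation.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
\begin{enumerate}
\item \emph{For every comparison set, $\psi$ is a Jacobi field.} Let $\eta_k$ vanish where $\rho\le1/k$, be equal to $1$ where $\rho\ge2/k$, and satisfy $|\nabla\eta_k|\le Ck$. Stability and Lemma \ref{l5} give
\begin{equation}\label{5.2}
0\le\Q(\psi\eta_k)=\Q(\psi,\psi\eta_k^2)+\int_\Sigma\psi^2|\nabla\eta_k|^2\le\int_\Sigma\psi^2|\nabla\eta_k|^2\longrightarrow0 .
\end{equation}
Let $\varphi\in C_c^\infty(\Sigma\cap Z)$. For large $k$, the Cauchy--Schwarz inequality for the non-negative form $\Q$ yields
$$\Q(\psi,\varphi)^2=\Q(\psi\eta_k,\varphi)^2\le\Q(\psi\eta_k)\,\Q(\varphi)\longrightarrow0 .$$
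By Lemma \ref{l4}, $\psi$ is a smooth non-negative solution of $L\psi=0$. By the strong maximum principle, either $\psi\equiv0$ or $\psi>0$ throughout $\Sigma\cap Z$.

\item \emph{The slices of $W$ are convex.} Take $M=\Sigma$. On a slice of $\Sigma$ close to $P_1$, choose a point $x$ which maximizes $x\cdot a$ for some horizontal unit vector $a$. Then $n(x)=a$ and $\psi(x)=0$. Hence $\psi\equiv0$. Each slice of $W$ lies in the convex hull of the corresponding slice of $\Sigma$, so
\begin{equation}\label{5.3}
(y-x)\cdot N(x)\le0\qquad\mbox{for }x\in\Sigma\cap Z,\ y\in W\mbox{ with }z(x)=z(y).
\end{equation}
Let $a,b\in W$ have the same height. By Sard's theorem, the segment $[a+v,b+v]$ is transversal to $\Sigma$ for almost all small $v\in\R^{m+1}$. If it met $\Sigma$, one of its end points would violate (\ref{5.3}). So these segments lie in $W$, and a neighbourhood of $[a,b]$ belongs to $W$ up to a null set. It follows that $[a,b]\subset W$.

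\item \emph{The height has no critical points.} Let $x_0\in\Sigma\cap Z$. As $W$ is connected, it contains a ball $B_{2r}(y_0)$ with $z(y_0)=z(x_0)$. For $x\in\Sigma$ near $x_0$ with $N'(x)\ne0$, apply (\ref{5.3}) to $y=y_0+(x-x_0)+r\,n(x)$. We obtain
$$(x_0-y_0)\cdot N\ \ge\ r\,|N'|\qquad\mbox{near }x_0 ,$$
and this holds trivially where $N'=0$. The left-hand side is a Jacobi field. It does not vanish identically near $x_0$, since $\Sigma$ contains no open piece of a horizontal hyperplane. Hence it is positive at $x_0$, and $N'(x_0)\ne0$. Together with Step 2 this proves (i).

\item \emph{Comparison sets are enclosed.} Let $M$ be arbitrary. If $\psi\equiv0$, then $M\cap Z\subset\overline W$ by (i). Assume therefore that $\psi>0$, and put $w:=\psi/|N'|$.

The slices of $\Sigma\cap Z$ are compact, connected and real analytic, so they contain no flat piece. Hence $S_E\ne0$ on a dense set. At each point of this set, Proposition \ref{p1} with $\varphi=\psi$ gives $dw=a\cdot dn$ with a uniformly bounded vector $a$. By continuity, such a relation holds at every point of $\Sigma\cap Z$.

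Let $n_0$ be a regular value of $n:\Sigma\cap Z\to S^{m-1}$. Then $w$ is locally constant on the smooth curve $n^{-1}(n_0)$. This curve meets each slice in the non-empty convex set on which $x\cdot n_0$ is maximal. So it is connected, and it approaches $\Gamma_1$, where $w$ tends to zero by Lemma \ref{l5}. This contradicts $\psi>0$.

Finally, two stable solutions enclose each other and thus coincide. This proves (ii).\qedhere
\end{enumerate}
\end{proof}

We close with the consequence for Plateau's problem. Recall that area minimizing hypersurfaces with smooth boundary may be singular for $m\ge7$.

\begin{corollary}\label{c2}
Let $m\ge2$, and let $T$ be a mass minimizing integral $m$-current in $\R^{m+1}$ whose boundary is $\Gamma_0\cup\Gamma_1$, with multiplicity one and any orientations. Then $\spt T$ is either $K_0\cup K_1$ or the smooth hypersurface of Theorem \ref{t2}. In the latter case it is diffeomorphic to $S^{m-1}\times[0,1]$ and its slices bound convex bodies.
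\end{corollary}

\begin{proof}
\begin{enumerate}
\item The set $M:=\spt T$ lies in the convex hull of $K_0\cup K_1$. Together with the boundary regularity theorem of Hardt and Simon \cite{HaS}, this shows that $T$ is a smooth hypersurface with boundary and of multiplicity one near $\Gamma_0\cup\Gamma_1$. The interior singular set is compact and has dimension at most $m-7$, see \cite{Gi}.

Each component of the regular set defines a minimizing current, whose boundary consists of those $\Gamma_j$ which it touches. By the convex hull property, either $M=K_0\cup K_1$, or the regular set $\Sigma$ is connected and has multiplicity one. Consider the second case. By the maximum principle, $M$ meets $P_j$ only along $\Gamma_j$, and transversally. So $M\cap Z$ is the boundary in $Z$ of a bounded open set $W$ of least perimeter, and $\Sigma$ is stable.

\item The singular set has zero $\mathcal H^{m-2}$-measure, and $M$ has Euclidean area growth. Hence there are functions $\zeta_k$ with values in $[0,1]$ which vanish near the singular set, are equal to $1$ outside its $1/k$-neighbourhood, and satisfy $\int_\Sigma|\nabla\zeta_k|^2\to0$. Since $\psi$ is bounded, (\ref{5.2}) holds with $\eta_k\zeta_k$ in place of $\eta_k$. Almost all segments in Step 2 above miss the singular set. So Steps 1 and 2 apply to the comparison set $M$, and the slices of $W$ are convex. They are non-empty, because $\Sigma$ connects $\Gamma_0$ with $\Gamma_1$.

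\item Let $x_0\in M\cap Z$, and choose $y_0\in W$ of the same height. Consider a thin tube about the horizontal ray from $y_0$ through $x_0$. Each parallel ray in this tube starts in $W$ and meets $W$ in a bounded interval. Thus $W$ is, within the tube, the subgraph of a bounded function. This function minimizes the non-parametric area locally in $BV$, so it is smooth by \cite[Theorem 14.13]{Gi}. Hence $x_0$ is a regular point, and Theorem \ref{t2} applies to $M$.\qedhere
\end{enumerate}
\end{proof}

\begin{thebibliography}{99}
\bibitem{An} B.~Andrews: Noncollapsing in mean-convex mean curvature flow. Geom. Topol. 16 (2012).
\bibitem{DG} G.~De Philippis, M.~Goldman: A two-point function approach to connectedness of drops in convex potentials. Comm. Anal. Geom. 30 (2022).
\bibitem{DHT} U.~Dierkes, S.~Hildebrandt, A.\,J.~Tromba: Regularity of Minimal Surfaces. Springer, 2010.
\bibitem{EWW} T.~Ekholm, B.~White, D.~Wienholtz: Embeddedness of minimal surfaces with total boundary curvature at most $4\pi$. Ann. of Math. 155 (2002).
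\bibitem{Es} J.\,M.~Espinar: The spherical cap conjecture for immersed disks. arXiv:2609.24766.
\bibitem{Gi} E.~Giusti: Minimal Surfaces and Functions of Bounded Variation. Birkh\"auser, 1984.
\bibitem{HaS} R.~Hardt, L.~Simon: Boundary regularity and embedded solutions for the oriented Plateau problem. Ann. of Math. 110 (1979).
\bibitem{HW} P.~Hartman, A.~Wintner: On the local behavior of solutions of non-parabolic partial differential equations. Amer. J. Math. 75 (1953).
\bibitem{HS} S.~Hildebrandt, F.~Sauvigny: Embeddedness and uniqueness of minimal surfaces solving a partially free boundary value problem. J. Reine Angew. Math. 422 (1991).
\bibitem{Ka} N.~Kapouleas: Compact constant mean curvature surfaces in Euclidean three-space. J. Differential Geom. 33 (1991).
\bibitem{Ko} N.\,J.~Korevaar: Convexity of level sets for solutions to elliptic ring problems. Comm. Partial Differential Equations 15 (1990).
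\bibitem{MN} D.~Maximo, I.~Nunes: Constant mean curvature disks with circular boundary. arXiv:2609.28929.
\bibitem{MP} W.\,H.~Meeks III, J.~P\'erez: The classical theory of minimal surfaces. Bull. Amer. Math. Soc. 48 (2011).
\bibitem{MW1} W.\,H.~Meeks III, B.~White: Minimal surfaces bounded by convex curves in parallel planes. Comment. Math. Helv. 66 (1991).
\bibitem{MW2} W.\,H.~Meeks III, B.~White: The space of minimal annuli bounded by an extremal pair of planar curves. Comm. Anal. Geom. 1 (1993).
\bibitem{Mu} F.~M\"uller: Projectability of stable, partially free $\mathcal H$-surfaces in the non-perpendicular case. arXiv preprint, 2020.
\bibitem{Ro} A.~Ros: Embedded minimal surfaces: forces, topology and symmetries. Calc. Var. Partial Differential Equations 4 (1996).
\bibitem{RS} A.~Ros, R.~Souam: On stability of capillary surfaces in a ball. Pacific J. Math. 178 (1997).
\bibitem{Sa} F.~Sauvigny: Fl\"achen vorgeschriebener mittlerer Kr\"ummung mit eineindeutiger Projektion auf eine Ebene. Math. Z. 180 (1982).
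\bibitem{Sc} R.~Schoen: Uniqueness, symmetry, and embeddedness of minimal surfaces. J. Differential Geom. 18 (1983).
\bibitem{Sh} M.~Shiffman: On surfaces of stationary area bounded by two circles, or convex curves, in parallel planes. Ann. of Math. 63 (1956).
\bibitem{Tr} M.~Traizet: On minimal surfaces bounded by two convex curves in parallel planes. Comment. Math. Helv. 85 (2010).
\bibitem{We} B.~Weinkove: Convexity of level sets and a two-point function. Pacific J. Math. 295 (2018).
\bibitem{Wh} B.~White: The maximum principle for minimal varieties of arbitrary codimension. Comm. Anal. Geom. 18 (2010).
\end{thebibliography}

\end{document}
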